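\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bB}{\mathbf B}
\newcommand{\En}{L^\infty_TL^2_x}
\newcommand{\St}{L^2_TL^\infty_x}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Weak dispersive perturbations of the Burgers equation]{Weak dispersive perturbations of the Burgers equation: local theory and global existence in the mass subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fractional KdV equation with dispersion $0<\alpha<1$ is locally well-posed in $H^r(\R)$ for $r\ge1-\alpha$ if $\alpha\le\frac12$, and for $r\ge\frac34(1-\alpha)$ if $\alpha>\frac12$. We also prove that smooth solutions are global for every $\alpha>\frac12$, as conjectured, and for $\alpha=\frac12$ below the mass of the ground state. Global well-posedness holds in the energy space for $\alpha\ge\frac35$.
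\end{abstract}

\section{Introduction}

This paper deals with real solutions of the Cauchy problem
\begin{equation}\label{eq}
\partial_tu-|D|^\alpha\partial_xu+u\partial_xu=0,\qquad u(0)=\phi,\qquad x\in\R,
\end{equation}
for $0<\alpha<1$, that is, between the Burgers and the Benjamin--Ono equations. The flow conserves
\[
M(u)=\int u^2dx,\qquad H(u)=\int\Big(\frac12\big||D|^{\frac\alpha2}u\big|^2-\frac16u^3\Big)dx .
\]
The scaling index is $\frac12-\alpha$, so $\alpha=\frac12$ is mass critical. Two questions have guided the study of \eqref{eq}.

\medskip
{\bf 1.} \emph{How far below $H^{3/2}$ can the local problem be solved?} Linares, Pilod and Saut \cite{LPS} proved well-posedness in $H^r$ for $r>\frac32-\frac{3\alpha}8$. Molinet, Pilod and Vento lowered this to $r>\frac32-\frac{5\alpha}4$ in \cite{MPV1}. In \cite{MPV2} they reached
\[
r>\tfrac32-\tfrac{\alpha}{1-\alpha}\ \ (\alpha\le\tfrac13),\qquad
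r>\tfrac32(1-\alpha)\ \ (\tfrac13\le\alpha\le\tfrac23),\qquad
r>1-\tfrac{3\alpha}4\ \ (\alpha\ge\tfrac23).
\]
To our knowledge these are the best available results.

\medskip
{\bf 2.} \emph{Which dispersion prevents blow-up?} It was conjectured in \cite{LPS}, with the support of the simulations of Klein and Saut \cite{KS}, that solutions are global when $\alpha>\frac12$. This was proved for $\alpha>\frac67$ in \cite{MPV1} and for $\alpha>\frac23$ in \cite{MPV2}. The latter paper covers the energy space $H^{\alpha/2}$ when $\alpha>\frac45$.

\medskip
Our first result lowers the local threshold for every $\alpha$.

\begin{theorem}\label{local}
Let $0<\alpha<1$, and set
\[
s(\alpha)=1-\alpha\ \text{ if }\alpha\le\tfrac12,\qquad s(\alpha)=\tfrac34(1-\alpha)\ \text{ if }\alpha>\tfrac12 .
\]
For each $A>0$ there is $T>0$ such that all data $\phi\in H^\infty$ with $\|\phi\|_{H^{s(\alpha)}}<A$ have smooth solutions on $[0,T]$. For every $r\ge s(\alpha)$, the map $\phi\mapsto u$ has a unique continuous extension
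\[
\{\phi\in H^r:\ \|\phi\|_{H^{s(\alpha)}}<A\}\longrightarrow C([0,T];H^r).
\]
Its values solve \eqref{eq} in the sense of distributions, and any two of them satisfy
\begin{equation}\label{lip}
\|u-u'\|_{L^\infty_TH^{-1/2}}\le C(A)\|\phi-\phi'\|_{L^2}.
\end{equation}
\end{theorem}

The second result answers Question 2 in the whole conjectured range. Let $\mathcal E=H^{\alpha/2}$ if $\alpha>\frac12$. If $\alpha=\frac12$, let $\mathcal E=\{\phi\in H^{1/4}:\|\phi\|_{L^2}<\|Q\|_{L^2}\}$, where $Q$ is the ground state of $|D|^{1/2}Q+Q=\frac12Q^2$ (see \cite{FL}).

\begin{theorem}\label{global}
Let $\frac12\le\alpha<1$.

(i) If $r\ge\max\{s(\alpha),\frac\alpha2\}$, the solutions with data in $\mathcal E\cap H^r$ are global, and the flow is continuous into $C([-T,T];H^r)$ for all $T$. In particular smooth data in $\mathcal E$ remain smooth for all time, and \eqref{eq} is globally well-posed in $H^{\alpha/2}$ when $\alpha\ge\frac35$.

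(ii) Every $\phi\in\mathcal E$ gives rise to a solution $u\in C(\R;H^{\alpha/2})$ which conserves $M$ and $H$ and is a limit of smooth solutions.

(iii) For $\phi$ in a dense $G_\delta$ subset of $\mathcal E$, all sequences of smooth solutions whose data tend to $\phi$ in $H^{\alpha/2}$ converge to the same limit in $C(\R;H^{\alpha/2})$, locally uniformly in time.
\end{theorem}

\begin{remark}
The earlier thresholds all tend to $\frac32$ as $\alpha\to0$, and the Burgers equation is ill-posed in $H^{3/2}$ \cite{LPS}. Since $s(\alpha)<1$, an arbitrarily weak dispersion of positive order in fact gains more than half a derivative. For $1\le\alpha\le2$, well-posedness above $\frac34(1-\alpha)$ is due to Ai and Liu \cite{AL}.
\end{remark}

\begin{remark}
Rough solutions are unique here as limits of smooth solutions. We do not prove unconditional uniqueness, nor do we treat the torus or general symbols, all of which \cite{MPV2} does at higher regularity. For $\frac12\le\alpha<\frac35$ we do not obtain continuous dependence at \emph{every} point of the energy space.
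\end{remark}

Let us describe the proof. We cut the solution into narrow frequency bands. On each band a normal form \cite{Sh} removes all quadratic terms except the transport by low frequencies. The corrected mass then obeys a local conservation law with a quartic source. Bands travelling at different speeds satisfy bilinear $L^2$ estimates, which follow from this law with no subdivision of the time interval. The resonant self-interaction of a band is a real potential, up to terms containing a factor $\partial_x(u\bar u)$, and an interaction Morawetz inequality controls that factor. This gives \emph{a priori} estimates in $H^{\alpha/2}$ exactly when $\alpha\ge\frac12$. For differences we also need an $L^2_tL^\infty_x$ bound, which we obtain for $\alpha>\frac12$ from a lossless Strichartz estimate.

Several of these ideas come from earlier work. Frequency localized density-flux identities and translation invariant bilinear Morawetz estimates were developed by Ifrim and Tataru for cubic equations \cite{IT1,IT2,IT4}; see also Planchon and Vega \cite{PV}. Our \emph{a priori} estimate corresponds, after scaling, to the time scale $\epsilon^{-6}$ of \cite{IT2}. The combination of a bounded normal form with a gauge is from \cite{ITBO,AL}, following \cite{Tao,HIKK}. Globalizing through an \emph{a priori} bound below the well-posedness threshold is the strategy of \cite{MPV2}.

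Section 2 contains the proof of Theorem \ref{local}, and Section 3 that of Theorem \ref{global}. Section 4 lists some open problems.

\subsection*{Notations}
We write $D=-i\partial_x$, $\omega(\xi)=\xi|\xi|^\alpha$, $\mathcal L=\partial_t-i\omega(D)$ and $f^h(x)=f(x+h)$. Norms $\|\cdot\|_p$ are taken over $[0,T]\times\R$, and
\[
\cN(f,g)=\sup_h\|f^hg\|_2,\qquad \cX(f,g)=\sup_h\|\partial_x(f^h\bar g)\|_2 .
\]
The letter $\nu$ denotes various probability measures in $x$, independent of $t$.

We identify a translation invariant multilinear operator with its symbol. Its $\cA$ norm is the least mass of a measure whose Fourier transform equals the symbol on the frequencies under consideration. The operator is thus a superposition of products of translates, with that total mass. The $\cA$ norm is submultiplicative and does not increase under linear substitutions.

A \emph{smooth solution} belongs to $C([0,T];H^\infty)$. We use the classical theory \cite{S}, \cite[Section 2]{LPS}: \eqref{eq} is locally well-posed in $H^r$ for $r>\frac32$, with continuous flow, and a solution in $H^r$, $r\ge2$, persists as long as it is bounded in $H^2$.

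\section{Proof of Theorem \ref{local}}

\subsection{Frequency bands}
Throughout this section
\begin{equation}\label{s}
0<s<1,\qquad s\ge\max\Big\{\frac{4-5\alpha}6,\ 1-\frac{3\alpha}2\Big\}.
\end{equation}
This holds for $s=s(\alpha)$, and for $s=\frac\alpha2$ if $\alpha\ge\frac12$. Fix
\[
0<\gamma<\min\{\alpha,\ s+\alpha-\tfrac12,\ s+2\alpha-1\}.
\]
Lemma \ref{trans} will provide an integer $n_0=n_0(\alpha)$. We set $n_1=n_0+\lceil10/\gamma\rceil$ and then take $\eta>0$ small in terms of $\alpha$ and $n_1$. In particular $(1+\eta)^{n_1}\le1.01$. Constants in $O(\eta)$ and $O(n_1\eta)$ depend only on $\alpha$. Other constants may depend on $\eta$.

For $k\ge0$ let
\[
N_k=(1+\eta)^k,\qquad c_k=\omega'(N_k),\qquad I_k=\{|\xi-N_k|\le3\eta N_k\}.
\]
Let $p_0$ be smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-1-\eta,1+\eta]$. For $k\ge1$ put $p_k(\xi)=1_{\xi>0}\big(p_0(\xi/N_k)-p_0(\xi/N_{k-1})\big)$. We write $u_k=p_k(D)u$, and likewise $\phi_k$ and $w_k$, so that $u=u_0+\sum_{k\ge1}(u_k+\bar u_k)$. Both $u_k$ and $\bar u_k$ are called \emph{blocks} of index $k$, and we distinguish them only when signs matter.

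Two indices are \emph{separated} if $|j-k|\ge n_1$, and \emph{near} otherwise. Define
\[
\Theta_{jk}=N_{j\vee k}^{-\frac\alpha2+\frac\gamma{10}(n_1-|j-k|)_+}.
\]
Thus $\Theta_{jk}\ge N_{j\vee k}^{-\alpha/2}$, with equality for separated indices. Moreover
\begin{equation}\label{Theta}
\Theta_{jk}\ge N_{j\vee k}^{1/2}\ \text{ if }|j-k|\le n_0,\qquad
\Theta_{jl}\lesssim N_k^{\gamma/2}\Theta_{jk}\ \text{ if }|l-k|\le5 .
\end{equation}

\subsection{Linear estimates}
Fix an even smooth $\chi$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. With $N=N_k$, let
\begin{gather*}
\kappa_k(\xi)=\big(\omega(\xi)-\omega(N)-c_k(\xi-N)\big)\chi\Big(\frac{\xi-N}{10\eta N}\Big),\\
\omega_k(\xi)=\omega(N)+c_k(\xi-N)+\kappa_k(\xi).
\end{gather*}
Then $\omega_k=\omega$ for $|\xi-N|\le5\eta N$. Our model equation is
\begin{equation}\label{model}
\cP_kz:=\partial_tz-i\omega_k(D)z+b\partial_xz+\tfrac12b_xz=iVz+F,
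\end{equation}
where $b$ and $V$ are real and $|b|\le\eta c_k$.

The kernel $\mathsf k$ of $\kappa_k(D)$ satisfies $\mathsf k(-y)=\overline{\mathsf k(y)}$ and $\int|y\mathsf k(y)|dy=O(\eta)c_k$. Also
\[
2\operatorname{Re}\big(i\bar z\,\kappa_k(D)z\big)=-i\partial_x\int\!\!\int_0^1y\mathsf k(y)\,z(x-y+\theta y)\,\bar z(x+\theta y)\,d\theta\,dy .
\]
Hence a solution of \eqref{model} satisfies, with $f=2\operatorname{Re}(\bar zF)$ and $C_0=C_0(\alpha)$,
\begin{equation}\label{flux}
\partial_t|z|^2=\partial_x(c_k|z|^2+\mathfrak j)+f,\qquad |\mathfrak j|\le C_0\eta c_k\,\nu*|z|^2 .
\end{equation}

\begin{definition}
A function $z\in L^\infty_TH^1\cap W^{1,\infty}_TL^2$ is a \emph{$k$-wave of size $d$} if $\|z\|_{\En}\le d$ and \eqref{flux} holds for some $\mathfrak j$, $\nu$ and $f$ with $\|f\|_1\le d^2$.
\end{definition}

A solution of \eqref{model}, or of $\partial_tz-c_k\partial_xz=F$, is therefore a $k$-wave of size
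\begin{equation}\label{size}
\big(\|z(0)\|_{L^2}^2+2\|zF\|_1\big)^{1/2}.
\end{equation}
We shall use that, if $\partial_t\varrho=\partial_xJ+f$ and $\partial_t\varrho'=\partial_xJ'+f'$, then
\begin{equation}\label{mor}
\frac d{dt}\iint_{x<y}\varrho(x)\varrho'(y)=\int(J\varrho'-\varrho J')\,dx+\iint_{x<y}\big(f(x)\varrho'(y)+\varrho(x)f'(y)\big).
\end{equation}

\begin{lemma}\label{trans}
Let $z$ be a $j$-wave of size $d$ and $z'$ a $k$-wave of size $d'$. If $|j-k|\ge n_0$, then $\cN(z,z')\le CN_{j\vee k}^{-\alpha/2}dd'$. If $T\le1$ and $z'$ has spectrum in $\{|\xi|\le2N_k\}$, then $\cN(z,z')\le C\Theta_{jk}dd'$ for all $j,k$.
\end{lemma}

\begin{proof}
Take $n_0>8C_0/\alpha$, and suppose that $j\ge k+n_0$. For small $\eta$ we have $c_j-c_k\ge4C_0\eta c_j$. Applying \eqref{mor} to $|z^h|^2$ and $|z'|^2$ gives
\[
(c_j-c_k)\|z^hz'\|_2^2\le2C_0\eta c_j\,\cN(z,z')^2+3d^2d'^2 .
\]
Take the supremum in $h$ and absorb the first term on the right. The case $k\ge j+n_0$ is symmetric. For $|j-k|<n_0$, use Bernstein's inequality and \eqref{Theta}.
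\end{proof}

The next lemma deals with bands travelling at almost the same speed.

\begin{lemma}\label{par}
Let $|k-l|\le2n_1$ and $N=N_k$. Let $z,\tilde z$ have spectrum in $I_k$ and solve \eqref{model} with the same $b,V$ and with sources $F,\tilde F$. Assume that $z$ and $\tilde z$ are bounded by $d$ in $\En$. Assume also that the product of either of them with $F$ or $\tilde F$ is bounded by $\lambda d^2$ in $L^1$, where $\lambda\ge1$. Let $z',\tilde z'$ satisfy the same assumptions with index $l$ and coefficients $b',V'$. Set $e=N_k\tilde z-Dz$, $e'=N_l\tilde z'-Dz'$ and
\[
E=\cN(e,z')+\cN(z,e')+N^{1-\alpha}\sup_h\big\|(|b^h|+|b'|)z^hz'\big\|_2 .
\]
Then $\cX(z,z')\le C(\lambda^{1/2}N^{1-\alpha/2}d^2+E)$.
\end{lemma}

\begin{proof}
Write $X=\cX(z,z')$, $Z=Dz+e$ and $Z'=Dz'+e'$. Let $J(f,g)$ be the sesquilinear operator with symbol $J_{12}=\frac{\omega(\xi_1)-\omega(\xi_2)}{\xi_1-\xi_2}$. Then
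\[
\partial_t(Z\bar z)=\partial_x\big(J(Z,z)-bZ\bar z\big)+N\tilde F\bar z+Z\bar F .
\]
Similar identities hold for $|z|^2$ and for the primed functions. The potentials do not appear in them. We apply \eqref{mor} to
\[
\operatorname{Re}\iint_{x<y}\big[(Z\bar z)(x)|z'(y)|^2-|z(x)|^2(Z'\bar z')(y)\big]\,dx\,dy
\]
and integrate in time. The boundary and source terms are at most $C\lambda Nd^4$. The terms with $b,b'$ equal
\[
-\operatorname{Re}\iint(b-b')\big(D(z\bar z')+e\bar z'-z\bar e'\big)\bar zz'\,dx\,dt,
\]
which is at most $CN^{\alpha-1}E(X+E)$ in modulus.

What remains is the real part of a quartic form on $\xi_1-\xi_2+\xi_3-\xi_4=0$. Its symbol is $J_{12}-J_{34}$, and it acts on
\[
\big(\hat Z(\xi_1)\hat z'(\xi_3)-\hat z(\xi_1)\hat Z'(\xi_3)\big)\overline{\hat z(\xi_2)\hat z'(\xi_4)} .
\]
On this hyperplane $\xi_2-\xi_3=\xi_1-\xi_4$, and $J_{12}-J_{34}=(\xi_2-\xi_3)\mathfrak g$, where
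\[
\mathfrak g=\int_0^1\!\!\int_0^1\omega''\big(\xi_3+\theta(\xi_1-\xi_2)+\theta'(\xi_2-\xi_3)\big)d\theta\,d\theta' .
\]
On our bands $\|\mathfrak g/\omega''(N)-1\|_\cA=O(n_1\eta)$. So the terms with $e$ or $e'$ are at most $CN^{\alpha-1}EX$.

The other terms carry the further factor $\xi_1-\xi_3$. Taking the real part replaces it by $\frac12(\xi_1-\xi_3+\xi_2-\xi_4)=\xi_1-\xi_4$. Their sum is therefore
\[
\omega''(N)\big(\|\partial_x(z\bar z')\|_2^2+O(n_1\eta)X^2\big).
\]
The same computation applies to all translates of $z,\tilde z$. Since $n_1\eta$ is small, we obtain $X^2\le C\lambda N^{2-\alpha}d^4+CE(X+E)$.
\end{proof}

\subsection{Strichartz estimates}
The following lemma is stated at frequency $N_0=1$ and will be used after rescaling.

\begin{lemma}\label{str}
There are $\varepsilon,C>0$, independent of $T$, with the following property. Let $u$ be a smooth solution and $b=\chi(D/\eta)u$. Assume that $\|u\|_{\En}\le\varepsilon$, and that $\cN(g,u)\le\varepsilon$ for every $0$-wave $g$ of size $1$. Let $v$ be a $0$-wave of size $d$ with spectrum in $I_0$. Assume that $\|g\,\cP_0v\|_1\le d$ whenever
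\begin{equation}\label{step}
g=\sum_i1_{J_i}(t)g_i,
\end{equation}
where the $J_i$ are disjoint intervals and the $g_i$ are $0$-waves of sizes $d_i$ with $\sum d_i^2\le1$. Then $\|v\|_{L^4_TL^\infty_x}\le Cd$.
\end{lemma}

\begin{proof}
\emph{Step 1: the phase.} For $|\xi-1|\le5\eta$ put
\[
c(\xi,\mu)=\int_0^1\omega_0'(\xi+\theta\mu)\,d\theta=1+\alpha+O(\eta),\qquad
\mathfrak m(\xi,\mu)=\frac{(\xi+\mu/2)\chi(\mu/\eta)}{c(\xi,\mu)-|\mu|^\alpha}.
\]
This is a smooth function of $(\xi,\mu,|\mu|^\alpha)$. Hence the kernel of each $\partial_\xi^j\mathfrak m(\xi,D)$ is bounded by $C_j\langle y\rangle^{-1-\alpha}$. Write $\mathfrak m=\mathfrak m_e+\mu\mathfrak m_o$, with $\mathfrak m_e,\mathfrak m_o$ real, bounded and even in $\mu$. By \eqref{eq} there is a real function $\varphi(t,x,\xi)$ with $\varphi(0,0,\xi)=0$ and
\[
\varphi_x=\mathfrak m_e(\xi,D)u,\qquad\varphi_t=\mathfrak m_e(\xi,D)\big(|D|^\alpha u-\tfrac12u^2\big).
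\]
Let $\psi=\varphi-i\mathfrak m_o(\xi,D)u$. It satisfies the same two identities with $\mathfrak m$ in place of $\mathfrak m_e$. By Bernstein's inequality, $\varphi_x$, $\varphi_t$, $\psi_x$, $\psi_t$, $\operatorname{Im}\psi$ and each of their $\xi$-derivatives are $\lesssim\varepsilon$ in modulus.

Take $\beta\in C_c^\infty(|\xi-1|<4\eta)$, real and equal to $1$ on $I_0$. Define
\[
\cT(t)f(x)=\frac1{2\pi}\int e^{i\Phi}\beta(\xi)\hat f(\xi)\,d\xi,\qquad \Phi=x\xi+t\omega(\xi)+\psi(t,x,\xi).
\]

\emph{Step 2: kernel bounds.} The kernel of $\cT(t)\cT(t')^*$ is an integral in $\xi$ with uniformly smooth amplitude and phase
\[
(x-y)\xi+(t-t')\omega(\xi)+\varphi(t,x,\xi)-\varphi(t',y,\xi).
\]
The $\xi$-derivatives of the last difference are $\lesssim\varepsilon(|x-y|+|t-t'|)$. If $|x-y|\ge10|t-t'|$, integration by parts bounds the kernel by $C\langle x-y\rangle^{-2}$. Otherwise van der Corput's lemma bounds it by $C\langle t-t'\rangle^{-1/2}$. By Schur's test and the Hardy--Littlewood--Sobolev inequality,
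\begin{equation}\label{TT}
\|\cT f\|_{\En}+\|\cT f\|_{L^4_TL^\infty_x}\lesssim\|f\|_{L^2}.
\end{equation}
Now take $t=t'$, replace $\psi$ by $\theta\psi$, differentiate in $\theta\in[0,1]$ and integrate by parts three times. This shows that the kernel of $\cT(t)\cT(t)^*-\beta(D)^2$ is $\lesssim\varepsilon\langle x-y\rangle^{-2}$. Therefore, for small $\varepsilon$,
\begin{equation}\label{inv}
\|v(t)\|_{L^\infty}\le2\|\cT(t)\cT(t)^*v(t)\|_{L^\infty}.
\end{equation}

\emph{Step 3: the error.} We have $e^{-i\psi}\omega_0(\xi+D)e^{i\psi}=\omega(\xi)+c(\xi,D)\psi_x+r_1$, where
\[
r_1=\int\mathsf k(y)e^{-iy\xi}\big(e^{i\Delta}-1-i\Delta\big)dy,\qquad\Delta=\psi(t,x-y,\xi)-\psi(t,x,\xi).
\]
Our choice of $\mathfrak m$ cancels the terms of $\cP_0e^{i\Phi}$ which are linear in $u$. What is left is
\[
\cP_0e^{i\Phi}=re^{i\Phi},\qquad r=i\big(b\psi_x-\tfrac12\mathfrak m(\xi,D)(u^2)-r_1\big).
\]
Since $\mathsf k$ is a Schwartz function and $\operatorname{Im}\Delta$ is bounded, $|\partial_\xi^jr|\lesssim W^2:=\nu*u^2$ for $j\le2$ and a suitable $\nu$. Multiply $r$ by a cutoff equal to $1$ on the support of $\beta$, and expand it in a Fourier series in $\xi$. With $f^n=f(\cdot+n)$, we get
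\begin{equation}\label{err}
\cP_0\cT f=\sum_{n\in\mathbb Z}r_n(t,x)\,\cT f^n,\qquad|r_n|\lesssim\langle n\rangle^{-2}W^2 .
\end{equation}
The same expansion shows that $\cT f$ has the regularity required of a wave.

Let $\Gamma=\sup_{\|f\|_{L^2}=1}\|W\cT f\|_2$, which is finite. By \eqref{size} and \eqref{err}, $\cT f$ is a $0$-wave of size $C(1+\Gamma)\|f\|_{L^2}$. Our hypothesis then gives $\Gamma\lesssim\varepsilon(1+\Gamma)$. Hence $\Gamma\lesssim1$.

\emph{Step 4: conclusion.} Let $Z(t)=\cT(t)^*v(t)$. Since $\cP_0-\partial_t$ is skew-adjoint,
\[
\tfrac d{dt}\langle Z,f\rangle=\langle\cP_0v,\cT f\rangle+\langle v,\cP_0\cT f\rangle .
\]
Take a partition $J_i=[t_i,t_{i+1})$ and functions $f_i$ with $\sum\|f_i\|_{L^2}^2\le1$. Up to a constant factor, $\sum1_{J_i}\cT f_i$ is of the form \eqref{step}. Using \eqref{err} and $\|Wv\|_2\lesssim d$, we find
\[
\sum_i|\langle Z(t_{i+1})-Z(t_i),f_i\rangle|\lesssim d .
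\]
So the continuous $L^2$-valued function $Z$ has supremum and $2$-variation $\lesssim d$. By the embedding $V^2\subset U^4$ \cite{KT,HHK}, such a function can be written as $\sum_n\lambda_nZ_n$, where $\sum|\lambda_n|\lesssim d$ and each $Z_n$ is a step function $\sum1_{J_i}f_i$ with $\sum\|f_i\|_{L^2}^4\le1$. Now \eqref{TT} gives $\|\cT Z\|_{L^4_TL^\infty_x}\lesssim d$, and we conclude by \eqref{inv}.
\end{proof}

\subsection{Normal forms}
From now on $u$ is a nonzero smooth solution with $\|\phi\|_{H^s}\le A$, and $T\le1$. We use the frequency envelope
\[
a_k=\sup_l\|\phi_l\|_{L^2}\min\big\{(N_l/N_k)^{s/2},(N_l/N_k)^3\big\}\ge\|\phi_k\|_{L^2}.
\]
The sequence $N_k^{s/2}a_k$ is nonincreasing and $N_k^3a_k$ is nondecreasing. By Young's inequality,
\begin{equation}\label{env}
\sum_kN_k^{2r}a_k^2\le C_r\|\phi\|_{H^r}^2\qquad(s\le r<3).
\end{equation}
Consequently
\begin{equation}\label{sums}
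a_k\le CN_k^{-s},\qquad\sum_ka_k\le Ca_0\le C,\qquad\sum_{m\le l}N_m^{1/2}a_m\le CN_l^{\alpha-\gamma}.
\end{equation}

We introduce a large integer $k_*$ and adopt three conventions.
\begin{itemize}
\item Constants may depend on $\alpha,s,A$, but not on $k_*$ or $T$.
\item Inside a bootstrap argument, $\lesssim$ may depend on the bootstrap constant $\Lambda$, whereas $C$ does not.
\item The symbol $o(1)$ denotes a quantity which is arbitrarily small, uniformly in $u$ and in all indices, if first $k_*$ is taken large and then $T$ small.
\end{itemize}

Let $w$ be a smooth real solution of the linearized equation
\begin{equation}\label{lin}
\mathcal Lw+\partial_x(uw)=0 .
\end{equation}
Put $\zeta=\xi_1+\xi_2$ and $\Omega=\omega(\xi_1)+\omega(\xi_2)-\omega(\zeta)$. For a bilinear operator $B$,
\[
\mathcal LB(f,g)=B(\mathcal Lf,g)+B(f,\mathcal Lg)+i(\Omega B)(f,g).
\]
For $k>k_*$ let $\chi_k=\chi(\cdot/\eta N_k)$ and $b=\chi_k(D)u$. Consider the symbols
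\begin{equation}\label{B}
\frac{\pi(\xi_1,\xi_2)\,\zeta p(\zeta)-(\xi_2+\xi_1/2)\chi_k(\xi_1)p(\xi_2)}{\Omega}.
\end{equation}
With $\pi=\frac12(1+\chi_k(\xi_1)-\chi_k(\xi_2))$, we call this symbol $B_k$ if $p=p_k$, and $\tilde B_k$ if $p=\tilde p_k:=\xi p_k/N_k$. With $\pi=1-p_0(\xi_2)$ and $p=p_k$, we call it $B_k'$. Set
\[
v_k=u_k+B_k(u,u),\qquad\tilde v_k=\tilde p_k(D)u+\tilde B_k(u,u),\qquad z_k=w_k+B_k'(u,w).
\]
These functions have spectrum in $I_k$. They satisfy
\begin{equation}\label{nf}
\cP_kv_k=G_k,\qquad\cP_k\tilde v_k=\tilde G_k,\qquad\cP_kz_k=G_k'-p_k(D)\partial_x(uw_0),
\end{equation}
where
\begin{align*}
G_k&=-\tfrac12B_k(\partial_xu^2,u)-\tfrac12B_k(u,\partial_xu^2)+(b\partial_x+\tfrac12b_x)B_k(u,u),\\
G_k'&=-\tfrac12B_k'(\partial_xu^2,w)-B_k'(u,\partial_x(uw))+(b\partial_x+\tfrac12b_x)B_k'(u,w),
\end{align*}
and $\tilde G_k$ is defined like $G_k$. The symbols of these cubic terms vanish unless the output frequency is in $I_k$.

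For $k\le k_*$ we set $b=0$ and $v_k=\tilde v_k=u_k$. We define $z_k$ and $G_k'$ by the formulas above, with
\[
B_k'=\big(1-p_0(\xi_1/10^3N_{k_*})\big)\,\zeta p_k(\zeta)/\Omega .
\]
In this case
\begin{equation}\label{nflow}
\mathcal Lz_k=G_k'-p_k(D)\partial_x\big(w\,p_0(D/10^3N_{k_*})u\big).
\end{equation}

\begin{lemma}\label{symb}
Restrict the above operators to blocks. Let $L$ be the largest input frequency, and let $m$ be the index of the block of $w$. In the cubic case let $M$ be the middle input frequency. The operators vanish unless $L\gtrsim N_{k\vee k_*}$, and
\begin{align*}
\|B_k\|_\cA+\|\tilde B_k\|_\cA&\lesssim L^{-\alpha},&\|B_k'\|_\cA&\lesssim L^{-\alpha}(1+N_k/N_m),\\
\|G_k\|_\cA+\|\tilde G_k\|_\cA&\lesssim L^{-\alpha}M,&\|G_k'\|_\cA&\lesssim L^{-\alpha}M(1+N_k/N_m).
\end{align*}
In the cubic case we sum over all placements of the given blocks.
\end{lemma}

\begin{proof}
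By strict convexity of $\omega$ on $\R_+$, the function $\Omega$ vanishes only on the lines $\xi_1=0$, $\xi_2=0$ and $\zeta=0$. Near the first of them,
\[
\Omega/\xi_1=|\xi_1|^\alpha-\int_0^1\omega'(\xi_2+\theta\xi_1)\,d\theta\ne0,
\]
and there are analogous formulas near the other two. A compactly supported smooth function of $(\xi_1,\xi_2,|\xi_1|^\alpha)$ has finite $\cA$ norm. Indeed, after subtracting its value at $|\xi_1|^\alpha=0$, the dyadic piece $|\xi_1|\sim\mu$ has norm $\lesssim\mu^\alpha$.

For $B_k$ and $\tilde B_k$, the numerator of \eqref{B} vanishes on the three lines. When $L\gg N_k$, it is $\zeta$ times a symbol of bounded $\cA$ norm. By scaling, the part of $B_k$ or $\tilde B_k$ where $\max|\xi_i|\sim L$ has norm $\lesssim L^{-\alpha}$, without any localization of the smaller frequency. Likewise, the corresponding part of $B_k'$ is $(1-p_0(\xi_2))/\xi_2$ times a symbol of norm $\lesssim L^{1-\alpha}$. Since $N_m\ll L$ forces $L\sim N_k$, the bilinear bounds follow. If one input frequency is at most $\eta N_k$, a derivative in the other variable gains a factor $N_k^{-1}$ in these bounds.

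Summing over the dyadic size of the intermediate frequencies gives the cubic bounds with $L$ in place of $M$. We also see that $B_k'(u,\partial_x(uw))$ has norm $\lesssim L^{1-\alpha}$. This settles the case $M\sim L$.

It remains to consider $k>k_*$ and $M\le\eta N_k/4$, so that $L\sim N_k$. Terms in which $\partial_x$ acts on the product of the two low blocks are acceptable. So is $B_k'(u,\partial_x(uw))$ when $w$ is low, because $M\ge N_m$. The other terms group into commutators
\[
(g\partial_x+\tfrac12g_x)B(g',f)-B(g',\partial_x(gf)),
\]
possibly with the two slots of $B$ exchanged. Here $f$ is the high block, $g$ is a low block of $u$, and $g'$ is the other low block. If $\xi,\mu,\mu'$ are their frequencies, the symbol is
\[
i(\mu'+\tfrac\mu2)B(\mu',\xi)-i\mu\int_0^1\partial_\xi(\xi B)(\mu',\xi+\theta\mu)\,d\theta .
\]
Its norm is at most a constant times $M$ times the bound for $B$.
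\end{proof}

Call a cubic term \emph{balanced} if its three input frequencies and $N_k$ are within a factor $100$ of one another. Otherwise call it \emph{unbalanced}. Order the four numbers as $L_1\ge\dots\ge L_4$. In an unbalanced term, the pairs $(L_1,L_3)$ and $(L_2,L_4)$ are both separated. Indeed, $L_2\ge L_1/4>25L_4$. And if $L_3\ge L_1/1.01$, any signed sum of the three top frequencies would have modulus at least $0.9L_1$, which is impossible. Thus the Cauchy--Schwarz inequality and two bilinear estimates gain a factor $L^{-\alpha}$ on unbalanced terms.

In the next two lemmas we assume that
\begin{equation}\label{hu}
\|u_l\|_{\En}\lesssim a_l,\qquad\cN(u_l,u_m)\lesssim\Theta_{lm}a_la_m\qquad\text{for all }l,m .
\end{equation}
Then $|b|\lesssim N_k^{\alpha-\gamma}$, so that $|b|\le\eta c_k$ when $k_*$ is large. We also let $g$ be a function such that, for some $j$ and $d$,
\begin{equation}\label{hg}
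\cN(g,u_l)\le d\,\Theta_{jl}a_l\qquad\text{for all }l .
\end{equation}

\begin{lemma}\label{unb}
If $j=k>k_*$, the unbalanced terms of $G_k$ or $\tilde G_k$, multiplied by $g$, have total $L^1$ norm $\lesssim N_k^{-\gamma}da_k$.
\end{lemma}

\begin{proof}
For inputs $l_1\ge l_2\ge l_3$ we get $dN_{l_1}^{-2\alpha}N_{l_2}a_{l_1}a_{l_2}a_{l_3}$. Here $a_{l_1}\lesssim a_k$. By \eqref{sums}, the sum is $\lesssim da_k\sum_{N_{l_1}\gtrsim N_k}N_{l_1}^{1-s-2\alpha}$.
\end{proof}

Write $\bB_k$ for either $B_k(u,u)$ or $\tilde B_k(u,u)$, and let $\rho_k=1+N_k^{1/2-\alpha}$.

\begin{lemma}\label{corr}
For $k>k_*$ we have $\|\bB_k\|_{\En}\lesssim N_k^{-\gamma}a_k$, and
\begin{align}
\cN(g,\bB_k)&\lesssim N_k^{-\gamma/2}d\,\Theta_{jk}a_k+R,\label{c1}\\
\cN(g,\bB_k)&\lesssim\rho_kN_k^{-\alpha/2}da_k+R\qquad\text{if }|j-k|\le2n_1.\label{c2}
\end{align}
Here $R=0$ unless $N_j\gtrsim N_k$, in which case
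\[
R=N_j^{-\alpha}\sup\big\{\|g\,u_l^hu_m^{h'}\|_2:\ l,m\text{ near }j,\ h,h'\in\R\big\}.
\]
\end{lemma}

\begin{proof}
Let $l\ge m$ be the indices of the two inputs. Then $N_l\gtrsim N_k$ and $a_l\lesssim a_k$. Put $u_m$ in $L^\infty$ and use \eqref{sums}. The terms with a given $l$ then have total modulus
\begin{equation}\label{pw}
\lesssim N_l^{-\gamma}\,\nu*|u_l| .
\end{equation}
This proves the first bound. It also handles, in both \eqref{c1} and \eqref{c2}, all $l$ which are separated from $j$. The terms with both $l$ and $m$ near $j$ give $R$.

Now let $l$ be near $j$ and $m$ separated from $j$. Putting $u_l$ in $L^\infty$ gives the bound
\[
N_l^{1/2-\alpha}a_l\cdot dN_j^{-\alpha/2}a_m .
\]
Summing in $m$ proves \eqref{c2}. If $N_m>\eta N_l$, this bound also suffices for \eqref{c1}, because then $N_l^{1/2-\alpha}a_m\lesssim N_l^{-\gamma}$. If $N_m\le\eta N_l$, then $|l-k|\le5$, and we use \eqref{pw} and \eqref{Theta} instead.
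\end{proof}

\subsection{\textit{A priori} estimates for smooth solutions}

\begin{proposition}\label{ap}
Assume \eqref{s}. If $k_*$ is large and then $T$ is small, depending only on $\alpha,s,A$, each $v_k$ is a $k$-wave of size $Ca_k$, and
\begin{gather}
\|u_k\|_{\En}\le Ca_k,\qquad\cN(u_j,u_k)\le C\Theta_{jk}a_ja_k,\label{ap1}\\
\|u_k\|_{\St}\le CT^{1/3}\big(\rho_kN_k^{1-\alpha/2}\big)^{1/3}a_k .\label{ap2}
\end{gather}
\end{proposition}

\begin{proof}
Let $f_k$ denote any of $u_k,v_k,\tilde v_k$. We assume that
\begin{equation}\label{boot}
\|f_k\|_{\En}\le\Lambda a_k,\qquad\cN(f_j,f_k)\le\Lambda\Theta_{jk}a_ja_k,
\end{equation}
and we prove the same bounds with $C$ in place of $\Lambda$. This is enough, for the following reasons. Since $u$ is smooth and $N_k^3a_k$ is nondecreasing, the best constant in \eqref{boot} is finite and continuous in $T$. Moreover $\|f_k(0)\|_{L^2}\le3a_k$ for large $k_*$, by \eqref{pw} at $t=0$.

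Define the finite quantities
\[
K=1+\sup_{|k-l|\le2n_1}\frac{\cX(f_k,f_l)}{\rho_kN_k^{1-\alpha/2}a_k^2},\qquad Y_k=K\rho_kN_k^{1-\alpha/2},
\]
where the supremum also runs over the choices of $f_k$ and $f_l$. No implicit constant below depends on $K$. Condition \eqref{s} is exactly what is needed for
\begin{equation}\label{key}
Y_k^{2/3}a_k\lesssim K^{2/3}N_k^{\alpha/2}.
\end{equation}

\emph{Step 1: Lebesgue norms.} Apply to $\varrho=|f_k|^2$ the Gagliardo--Nirenberg inequalities
\begin{gather*}
\|\varrho\|_{L^2}\lesssim\|\varrho\|_{L^1}^{2/3}\|\varrho_x\|_{L^2}^{1/3},\qquad
\|\varrho\|_{L^3}\lesssim\|\varrho\|_{L^1}^{5/9}\|\varrho_x\|_{L^2}^{4/9},\\
\|\varrho\|_{L^\infty}\lesssim\|\varrho\|_{L^1}^{1/3}\|\varrho_x\|_{L^2}^{2/3}.
\end{gather*}
H\"older's inequality in time gives
\begin{equation}\label{Lp}
\begin{gathered}
\|f_k\|_4^2\lesssim T^{1/3}Y_k^{1/3}a_k^2,\qquad\|f_k\|_6^3\lesssim T^{1/6}Y_k^{2/3}a_k^3,\\
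\|f_k\|_{\St}\lesssim T^{1/3}Y_k^{1/3}a_k .
\end{gathered}
\end{equation}
Take $g=f_j$ in Lemma \ref{corr}. By \eqref{key} and \eqref{Lp},
\begin{equation}\label{R}
R\lesssim T^{1/6}K^{2/3}N_j^{-\alpha/2}a_j^2 .
\end{equation}
Hence
\begin{equation}\label{near}
\cN(f_j,\bB_k)\lesssim K^{2/3}\rho_kN_k^{-\alpha/2}a_k^2\qquad(|j-k|\le2n_1).
\end{equation}

\emph{Step 2: the sources.} Let $k>k_*$, $N=N_k$, and
\[
U=\sum_{l\text{ near }k}u_l,\qquad V=-\frac{\big||D|^{(1-\alpha)/2}U\big|^2}{2^{1+\alpha}-2}.
\]
We claim that $F_k=G_k-iVv_k$ and $\tilde F_k=\tilde G_k-iV\tilde v_k$ satisfy
\begin{equation}\label{src}
\|f_kF_k\|_1+\|f_k\tilde F_k\|_1\lesssim\big(N^{-\gamma}+T^{1/3}K^{4/3}\big)a_k^2 .
\end{equation}
The two proofs are identical, with $p=p_k$ or $p=\tilde p_k$, so we treat $F_k$. Lemma \ref{unb} handles the unbalanced terms. We show that each remaining term contributes at most a constant times
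\begin{equation}\label{target}
N^{-\alpha}\cdot Y_ka_k^2\cdot T^{1/3}Y_k^{1/3}a_k^2,
\end{equation}
which suffices by \eqref{key}.

Consider a balanced term with an input $u_l$ separated from $k$. Its symbol has norm $\lesssim N^{1-\alpha}$. Use \eqref{boot} for $f_ku_l$ and put the two other factors in $L^4$. This gives \eqref{target}.

The other balanced terms add up to $G_k$ evaluated at $U+\bar U$. For this input $b=0$, and only the terms with two factors $U$ and one factor $\bar U$ survive. Those containing $\partial_x(U\bar U)$ are bounded by \eqref{target}, by the definition of $K$ and \eqref{Lp}. There remains
\[
-\tfrac12B_k(\partial_xU^2,\bar U)-\tfrac12B_k(\bar U,\partial_xU^2).
\]
As an operator on $\hat U(\xi_1)\overline{\hat U(\xi_2)}\hat U(\xi_3)$, it has the smooth symbol
\[
-\frac i2\,\frac{(\xi_1+\xi_3)\,\zeta p(\zeta)}{\Omega(\xi_1+\xi_3,-\xi_2)},\qquad\zeta=\xi_1-\xi_2+\xi_3 .
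\]
At $\xi_1=\xi_2=\xi_3=\xi$ this equals $-i\xi^{1-\alpha}p(\xi)/(2^{1+\alpha}-2)$. So does the symbol of $iVp(D)U=iVp(D)u$. By Taylor's formula, the difference of the two symbols is
\[
(\xi_1-\xi_2)r_1+(\xi_3-\xi_2)r_2,\qquad\|r_1\|_\cA+\|r_2\|_\cA\lesssim N^{-\alpha}.
\]
It is thus a superposition of terms $\partial_x(U^h\bar U^{h'})U^{h''}$, and we get \eqref{target} again.

Finally, the term $iV\bB_k$ contributes at most $\|V\|_2\,\cN(f_k,\bB_k)$. This is bounded by \eqref{target}, by \eqref{Lp} and \eqref{near}. The claim is proved.

\emph{Step 3: the bound for $K$.} If $k\le k_*+2n_1$, the quotient defining $K$ is $o(1)$ by Bernstein's inequality. Otherwise apply Lemma \ref{par} to $(v_k,\tilde v_k)$ and $(v_l,\tilde v_l)$. By \eqref{src} we may take $\lambda\lesssim K^{4/3}$. We have $e=N_k\tilde B_k(u,u)-DB_k(u,u)$, which is estimated by \eqref{near}, and similarly for $e'$. The blocks of $b$ and $b'$ are separated from $k$ and $l$, so
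\[
N^{1-\alpha}\big\|(|b^h|+|b'|)v_k^hv_l\big\|_2\lesssim N^{1-\alpha}\cdot N^{1/2}a_k\cdot N^{-\alpha/2}a_k\sum_ma_m\lesssim\rho_kN^{1-\alpha/2}a_k^2 .
\]
Therefore $\cX(v_k,v_l)\lesssim K^{2/3}\rho_kN^{1-\alpha/2}a_k^2$. Now
\[
u_k=v_k-B_k(u,u),\qquad\tilde v_k=N_k^{-1}Du_k+\tilde B_k(u,u),
\]
and $\cX\lesssim N\cN$ at these frequencies. By \eqref{near}, the same bound holds for every $\cX(f_k,f_l)$. Thus $K\lesssim K^{2/3}$, that is, $K\lesssim1$.

\emph{Step 4: conclusion.} For $k>k_*$, \eqref{size} and \eqref{src} show that $v_k$ and $\tilde v_k$ are $k$-waves of size $Ca_k$. The same holds for $k\le k_*$, since
\[
\|(\partial_t-c_k\partial_x)u_k\|_{\En}\lesssim N_k^2a_0\lesssim N_{k_*}^5a_k
\]
and $T$ is small. Lemma \ref{trans} now gives \eqref{boot} with constant $C$ for the functions $v_k,\tilde v_k$. By Lemma \ref{corr} and \eqref{R},
\[
\|\bB_k\|_{\En}=o(1)a_k,\qquad\cN(f_j,\bB_k)=o(1)\Theta_{jk}a_ja_k .
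\]
So the bounds pass to $u_k$, and the bootstrap closes. Estimate \eqref{ap2} follows from \eqref{Lp}.
\end{proof}

\subsection{The $\St$ bound}
For the rest of this section $s=s(\alpha)$. We want to prove that
\begin{equation}\label{S}
\|u_k\|_{\St}\le o(1)N_k^{(\alpha-1)/2}\qquad\text{for all }k .
\end{equation}

\begin{lemma}\label{wave}
If \eqref{S} holds, every $j$-wave $g$ of size $d$ satisfies $\cN(g,u_k)\le Cd\,\Theta_{jk}a_k$ for all $k$.
\end{lemma}

\begin{proof}
Let $d_1=\sup_k\cN(g,u_k)/(\Theta_{jk}a_k)$, which is finite. Apply Lemma \ref{corr} with $d_1$ in place of $d$. By \eqref{S} and Bernstein's inequality,
\[
R\lesssim N_j^{-\alpha}d\max_{l,m\text{ near }j}\|u_l\|_{\St}\|u_m\|_\infty\le o(1)dN_j^{-\alpha/2}a_j .
\]
Together with Lemma \ref{trans} for $g$ and $v_k$, this gives $d_1\le Cd+o(1)(d_1+d)$.
\end{proof}

\begin{proposition}
Estimate \eqref{S} holds.
\end{proposition}

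\begin{proof}
If $\alpha\le\frac12$, it follows from \eqref{ap2} and $a_k\le CN_k^{\alpha-1}$. Let $\alpha>\frac12$. We assume that
\begin{equation}\label{boot2}
\|u_k\|_{L^4_TL^\infty_x}\le\Lambda N_k^{(1-\alpha)/4}a_k
\end{equation}
and improve $\Lambda$ to $C$. Since $s=\frac34(1-\alpha)$, \eqref{boot2} implies \eqref{S}, with a factor $T^{1/4}$. For $k\le k_*$ the improvement follows from Bernstein's inequality.

Let $k>k_*$ and $N=N_k$. For a $k$-wave $g$ of size $1$, use Lemma \ref{wave} on the blocks separated from $k$ and \eqref{S} on the others. We get
\[
\cN(g,u)\le CN^{-\alpha/2}+o(1)N^{(\alpha-1)/2}=o(1)N^{(\alpha-1)/2}.
\]
Also $N^{1/2-\alpha}\|u\|_{\En}=o(1)$. These are the two smallness assumptions of Lemma \ref{str} for the rescaled solution $N^{-\alpha}u(t/N^{1+\alpha},x/N)$. The rescaling turns $k$-waves into $0$-waves and $\cP_k$ into a multiple of $\cP_0$.

Next let $g$ be as in \eqref{step}, but built from $k$-waves. By Lemma \ref{wave}, it satisfies \eqref{hg} with $j=k$ and $d=C$. Lemma \ref{unb} for the unbalanced terms and \eqref{S} for the balanced ones give
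\[
\|gG_k\|_1\lesssim N^{-\gamma}a_k+N^{1-\alpha}a_k\max_{N_l\sim N}\|u_l\|_{\St}^2=o(1)a_k .
\]
Lemma \ref{str} therefore yields $\|v_k\|_{L^4_TL^\infty_x}\le CN^{(1-\alpha)/4}a_k$. Finally, $N_l^{(1-\alpha)/4}a_l$ is nonincreasing because $\frac{1-\alpha}4\le\frac s2$. So \eqref{pw} gives $\|\bB_k\|_{L^4_TL^\infty_x}\lesssim N^{-\gamma}N^{(1-\alpha)/4}a_k$, which closes the bootstrap.
\end{proof}

\subsection{Lipschitz bound of the flow}
Let $\sigma=1-\frac\alpha2-s$. This equals $\frac\alpha2$ if $\alpha\le\frac12$ and $\frac{1+\alpha}4$ otherwise. In both cases
\begin{equation}\label{sig}
0<\sigma<\tfrac12,\qquad 2-2\alpha-2s<\sigma<s+2\alpha-1 .
\end{equation}

\begin{proposition}\label{linprop}
If $T$ is small in terms of $\alpha$ and $A$, smooth solutions of \eqref{lin} satisfy $\|w_k\|_{\En}\le CN_k^\sigma\|w(0)\|_{L^2}$.
\end{proposition}

\begin{proof}
Let $d_k=N_k^\sigma$, and normalize $w$ so that $\|w_k(0)\|_{L^2}\le1$ for all $k$. For $g_k\in\{w_k,z_k\}$ we assume that
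\begin{equation}\label{boot3}
\begin{gathered}
\|g_k\|_{\En}\le\Lambda d_k,\qquad\cN(g_j,u_k)\le\Lambda\Theta_{jk}d_ja_k,\\
\cN(g_j,g_k)\le\Lambda\Theta_{jk}d_jd_k,
\end{gathered}
\end{equation}
and we again improve $\Lambda$ to $C$.

\emph{Step 1: the correction.} Let $(g,d)$ be $(u_j,a_j)$ or $(g_j,d_j)$. We claim that
\begin{equation}\label{cw}
\|B_k'(u,w)\|_{\En}=o(1)d_k,\qquad\cN(g,B_k'(u,w))=o(1)d\,\Theta_{jk}d_k .
\end{equation}
Consider the terms $B_k'(u_l,w_m)$. The first two cases below occur only for $k>k_*$.

If $N_l\le\eta N_m$, then $|m-k|\le5$. The sum over $l$ is $\lesssim N_k^{-\gamma}\nu*|w_m|$ in modulus, and we conclude by \eqref{Theta}.

If $N_m\le\eta N_l$, then $|l-k|\le5$. Since $\sigma<\frac12$, the sum over $m$ is bounded by a constant times
\[
N_k^{1-\alpha}\sum_mN_m^{-1/2}d_m\,\nu*|u_l|\lesssim N_k^{1-\alpha}\nu*|u_l| .
\]
Now $N_k^{1-\alpha}a_l\lesssim N_k^{-\alpha/2}d_k$ and $\gamma<\alpha$, so we conclude by \eqref{Theta} again.

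In the remaining case $N_l\sim N_m\gtrsim N_{k\vee k_*}$. The output has frequency $\lesssim N_k$, so it is unchanged by convolution with a bump function at scale $N_k^{-1}$. The Cauchy--Schwarz inequality in this convolution gives
\[
|B_k'(u_l,w_m)|\lesssim N_l^{-\alpha}N_k^{1/2}d_l\,(\nu*|u_l|^2)^{1/2}.
\]
We have $a_l=o(1)N_l^{\alpha-1/2}$. We also have
\[
\cN(g,u_l)=o(1)dN_{j\vee l}^{-\alpha/2}N_l^{\alpha-1/2},
\]
by \eqref{ap1} or \eqref{boot3} if $l$ is separated from $j$, and by \eqref{S} if not. So these terms satisfy \eqref{cw} with the additional factor $(N_k/N_l)^{1/2-\sigma}$, which is summable. This proves \eqref{cw}. The same argument at $t=0$ gives $\|z_k(0)\|_{L^2}\le2d_k$, which starts the bootstrap.

\emph{Step 2: the sources.} Take an unbalanced term of $G_k'$ with inputs $u_{l_1},u_{l_2},w_m$, where $l_1\ge l_2$. By Lemma \ref{symb}, its contribution to $d_k^{-2}\|z_kG_k'\|_1$ is at most a constant times
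\[
L^{-2\alpha}M\Big(1+\frac{N_k}{N_m}\Big)N_{l_1}^{-s}N_{l_2}^{-s}\Big(\frac{N_m}{N_k}\Big)^\sigma .
\]
If $N_m\ge N_k/10$, we use $M\le N_{l_1}$ and get $L^{1-2\alpha-s+\sigma}$. Otherwise $N_{l_1}\sim L$ and $M\le N_{l_2}+N_m$, and we get
\[
L^{1-\sigma-2\alpha-s}\big(N_{l_2}^{1-s}+N_m^\sigma\big)\lesssim L^{2-2\alpha-2s-\sigma}+L^{1-2\alpha-s}.
\]
All these exponents are negative by \eqref{sig}. For each $L\gtrsim N_{k_*}$ there are $\lesssim\log^2L$ terms, so the sum is $o(1)$. The balanced terms contribute
\[
\lesssim N_k^{1-\alpha}\max_{N_l\sim N_k}\|u_l\|_{\St}^2=o(1).
\]

For $k>k_*$, the last term of \eqref{nf} satisfies
\[
\|p_k(D)\partial_x(uw_0)\|_{L^1_TL^2_x}\lesssim T^{1/2}N_k^{1-\alpha/2}a_k\lesssim T^{1/2}d_k .
\]
For $k\le k_*$, \eqref{nflow} shows that $(\partial_t-c_k\partial_x)z_k-G_k'$ is bounded in $\En$ by a constant depending on $k_*$ and $\Lambda$. It is therefore $o(1)$ in $L^1_TL^2_x$. By \eqref{size}, each $z_k$ is a $k$-wave of size $Cd_k$.

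\emph{Step 3: conclusion.} Lemmas \ref{trans} and \ref{wave} give \eqref{boot3} with constant $C$ for the $z_k$. Then \eqref{cw} transfers these bounds to the $w_k$.
\end{proof}

\subsection{Existence and continuity of the flow map}
Proposition \ref{ap} and \eqref{env} bound a smooth solution in $H^2$ on any subinterval of $[0,T]$ on which it exists, with $T=T(\alpha,A)$. So it exists on all of $[0,T]$.

Let $\phi,\phi'$ be smooth data in the ball $\|\cdot\|_{H^s}<A$. By the classical energy estimates, the solution with datum $\phi+\tau(\phi'-\phi)$ is $C^1$ in $\tau\in[0,1]$, and its $\tau$-derivative solves \eqref{lin}. Since $\sigma<\frac12$, Proposition \ref{linprop} gives \eqref{lip} for smooth solutions.

Let $s\le r<3$, and let $\phi^{(n)}$ be smooth data converging in $H^r$ to a point of the ball. By \eqref{env} and the subadditivity of the envelope, the sequences $(N_k^ra_k^{(n)})_k$ converge in $\ell^2$. Then \eqref{ap1} gives
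\begin{equation}\label{tail}
\lim_{k_0\to\infty}\ \sup_n\sum_{k\ge k_0}N_k^{2r}\|u_k^{(n)}\|_{\En}^2=0 .
\end{equation}
By \eqref{lip} and \eqref{tail}, $(u^{(n)})$ is a Cauchy sequence in $C([0,T];H^r)$. Its limit does not depend on the approximating sequence. It solves \eqref{eq}, because $r>0$, and it satisfies \eqref{lip}. A diagonal argument shows that the extended map is continuous. For $r\ge3$ the result follows from the case $r=2$ and the classical theory. This completes the proof of Theorem \ref{local}.\qed

\section{Global solutions}

\begin{proof}[Proof of Theorem \ref{global}]
We consider positive times, since $u(-t,-x)$ is also a solution. For $\alpha>\frac12$, the inequality
\[
\|u\|_{L^3}^3\lesssim\big\||D|^{\alpha/2}u\big\|_{L^2}^{1/\alpha}\|u\|_{L^2}^{3-1/\alpha}
\]
shows that $M$ and $H$ control the $H^{\alpha/2}$ norm. For $\alpha=\frac12$, the ground state $Q$ is an optimizer of this inequality \cite{FL}, and $H(Q)=0$ by the Pohozaev identities \cite[Section 4]{LPS}. Hence
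\[
H(u)\ge\frac12\Big(1-\frac{\|u\|_{L^2}}{\|Q\|_{L^2}}\Big)\big\||D|^{1/4}u\big\|_{L^2}^2 .
\]
In both cases a smooth solution with $\phi\in\mathcal E$ satisfies $\|u(t)\|_{H^{\alpha/2}}\le A$ on its lifespan, with $A$ locally uniform in $\phi\in\mathcal E$.

Since $s=\frac\alpha2$ satisfies \eqref{s}, Proposition \ref{ap} applies on successive time intervals of a fixed length. If $\|u_k(t_0)\|_{L^2}\le C'a_k$ for all $k$, then the envelope of $u(t_0)$ is at most $C'a_k$, by the monotonicity properties of $(a_k)$. Iterating, we get
\begin{equation}\label{exp}
\|u_k(t)\|_{L^2}\le Ce^{Ct}a_k,\qquad\|u(t)\|_{H^r}\le C_re^{Ct}\|\phi\|_{H^r}\quad(\tfrac\alpha2\le r<3).
\end{equation}
The case $r=2$ shows that smooth solutions are global.

(i) For $r<3$, \eqref{exp} bounds smooth approximations uniformly in $H^r$ on any bounded time interval. So Theorem \ref{local} can be iterated with a fixed step. For $r\ge3$ we use the case $r=2$ and the classical theory.

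(ii) Let smooth data $\phi^{(n)}$ tend to $\phi\in\mathcal E$ in $H^{\alpha/2}$. By \eqref{exp}, the solutions satisfy \eqref{tail} with $r=\frac\alpha2$, for every $T$. Their time derivatives are bounded in $H^{-3}$.

Let $\vartheta_R=\vartheta(\cdot/R)$, where $R\ge1$ and $\vartheta\ge0$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. With $J$ as in Lemma \ref{par}, we have $\partial_tu^2=\partial_x(J(u,u)-\frac23u^3)$ and
\[
|J_{12}|\lesssim\langle\xi_1\rangle^{\alpha/2}\langle\xi_2\rangle^{\alpha/2}\langle\xi_1-\xi_2\rangle .
\]
Therefore
\[
\Big|\frac d{dt}\int\vartheta_R\,(u^{(n)})^2dx\Big|\lesssim A^2\int\langle\mu\rangle\big|\widehat{\vartheta_R'}(\mu)\big|d\mu+\frac{A^3}R\lesssim\frac1R .
\]
The sequence is thus tight in space as well as in frequency. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([-T,T];H^{\alpha/2})$ for all $T$. The limit solves \eqref{eq} and conserves $M$ and $H$.

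(iii) The smooth flow maps a dense subset of $\mathcal E$ into the complete metrizable space $C(\R;H^{\alpha/2})$. It has a limit exactly at the points where its oscillation vanishes, and these points form a $G_\delta$ set. It remains to check that this set contains every smooth $\phi\in\mathcal E$. If $u$ is the solution with such a datum, then
\[
\frac d{dt}\|u^{(n)}-u\|_{L^2}^2=-\int u_x\,(u^{(n)}-u)^2dx .
\]
So $u^{(n)}\to u$ in $C([-T,T];L^2)$. By \eqref{tail}, the convergence holds in $C([-T,T];H^{\alpha/2})$.
\end{proof}

\section{Varia and open problems}

\subsection{The energy space}
For $\frac12\le\alpha<\frac35$ we do not know whether the set in Theorem \ref{global}(iii) is all of $\mathcal E$. The following heuristic shows the obstacle. Take a wave packet of frequency $N$, width $N^{(\alpha-1)/2}$ and unit $H^s$ norm, so that it disperses on the unit time scale. The resonant cubic term acts on it at the rate
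\[
N^{1-\alpha}|u|^2\sim N^{\frac32(1-\alpha)-2s}.
\]
This is not perturbative when $s<\frac34(1-\alpha)$. In Proposition \ref{ap} the main part of this term is a real potential and does no harm. That structure is lost in the linearized equation.

\subsection{The local threshold}
We make no claim that $s(\alpha)$ is optimal. Its jump at $\alpha=\frac12$ comes from Lemma \ref{str}, which needs the rescaled mass to be small. It would be interesting to know whether the threshold $\frac34(1-\alpha)$ persists for $\alpha\le\frac12$. Note that the \emph{a priori} bounds of Proposition \ref{ap} already hold in the larger range \eqref{s}.

\begin{thebibliography}{99}
\bibitem{AL} A. Ai and G. Liu, \emph{The dispersion generalized Benjamin--Ono equation}, arXiv:2407.01472.
\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.
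\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.
\bibitem{HIKK} S. Herr, A. D. Ionescu, C. E. Kenig and H. Koch, \emph{A para-differential renormalization technique for nonlinear dispersive equations}, Comm. Partial Differential Equations 35 (2010), 1827--1875.
\bibitem{ITBO} M. Ifrim and D. Tataru, \emph{Well-posedness and dispersive decay of small data solutions for the Benjamin--Ono equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019), 297--335.
\bibitem{IT1} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, arXiv:2205.12212.
\bibitem{IT2} M. Ifrim and D. Tataru, \emph{Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, arXiv:2210.17007.
\bibitem{IT4} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, arXiv:2410.10052.
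\bibitem{KS} C. Klein and J.-C. Saut, \emph{A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation}, Phys. D 295/296 (2015), 46--65.
\bibitem{KT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005), 217--284.
\bibitem{LPS} F. Linares, D. Pilod and J.-C. Saut, \emph{Dispersive perturbations of Burgers and hyperbolic equations I: local theory}, SIAM J. Math. Anal. 46 (2014), 1505--1537.
\bibitem{MPV1} L. Molinet, D. Pilod and S. Vento, \emph{On well-posedness for some dispersive perturbations of Burgers' equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1719--1756.
\bibitem{MPV2} L. Molinet, D. Pilod and S. Vento, \emph{Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation}, arXiv:2506.17801.
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 261--290.
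\bibitem{S} J.-C. Saut, \emph{Sur quelques g\'en\'eralisations de l'\'equation de Korteweg--de Vries}, J. Math. Pures Appl. 58 (1979), 21--61.
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.
\bibitem{Tao} T. Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\R)$}, J. Hyperbolic Differ. Equ. 1 (2004), 27--49.
\end{thebibliography}
\end{document}
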